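\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\Od}{\Omega^\delta}
\newcommand{\hf}{\tfrac12}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand\Re{\mathrm{Re}\,}
\renewcommand\Im{\mathrm{Im}\,}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\begin{document}
\title{The critical Ising model with random boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that independent symmetric random boundary conditions on flat parts of the boundary become free boundary conditions in the scaling limit of the critical square-lattice Ising model. The result is quenched, and it covers boundary spins chosen by fair coin tosses. We also show that the effective variance of the boundary field at scale $L$ is of order $1/\log L$. This confirms Cardy's 1991 prediction that a random boundary field is marginally irrelevant.
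\end{abstract}

\section{Introduction}

Smirnov's fermionic observables \cite{Smi,CS} have led to a description of the scaling limit of the critical planar Ising model with boundary conditions that are plus, minus or free on finitely many arcs. The interfaces converge to SLE${}_3$ and its variants \cite{CDHKS,HK,IzyFree,Izy}, and the correlations converge to those of conformal field theory \cite{CHI15,CHI21}. In these results, the number of points where the boundary condition changes stays bounded as the mesh tends to zero.

Suppose instead that each boundary spin is chosen by a coin toss. Along a free boundary, spin correlations decay like the inverse distance, so a field spread over $L$ boundary sites starts to matter when its sum is of order $\sqrt L$. This is also the size of a sum of $L$ random signs. The disorder is therefore \emph{marginal}: dimension counting does not tell whether it survives in the scaling limit.

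In 1991, J.~Cardy \cite{Cardy} treated weak boundary disorder by a perturbative renormalization group computation. He predicted that it is marginally irrelevant: the model flows to the free boundary condition, and a field of variance $\tau^2$ acts at scale $L$ like one of variance $\tau^2/(1+\mathrm{const}\cdot\tau^2\log L)$. Simulations support this \cite{PBTI}. Random boundary conditions have been studied rigorously at low temperature \cite{ENS}, but we know of no proof of either prediction at criticality, for any fixed strength of the disorder.

\subsection{Statements of the main results}

Let $\Od$ be a finite subset of $\delta\Z^2$. A \emph{boundary edge} $e$ joins a site $u(e)\in\Od$ to a site outside $\Od$, and a \emph{boundary condition} $\xi$ assigns to each such edge a number $\xi_e\in[-1,1]$. The critical Ising measure $\mu_\xi$ gives to $\sigma\in\{\pm1\}^{\Od}$ a probability proportional to
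$$
\exp\Big(\beta\sum_{u\sim u'}\sigma_u\sigma_{u'}+\beta\sum_e\xi_e\sigma_{u(e)}\Big),\qquad \tanh\beta=\alpha:=\sqrt2-1.
$$
The values $\xi_e=\pm1$ correspond to fixed boundary spins, and $\xi_e=0$ to a free boundary.

Let $\Gamma$ be a finite union of horizontal and vertical segments, disjoint except for their endpoints. We assume that every point of $\Gamma$ other than an endpoint has a neighborhood in which, for small $\delta$, $\Od$ is a lattice half-plane whose boundary row converges to the segment. Let $\Gamma^\delta$ be a set of boundary edges lying within distance $o(1)$ of $\Gamma$ and containing, for small $\delta$, all boundary edges in each such neighborhood. Nothing is assumed about the rest of the boundary or about the topology of $\Od$.

\begin{theorem}\label{thm:main}
Let $\xi_e$, $e\in\Gamma^\delta$, be independent symmetric random variables with values in $[-1,1]$, and let $\xi$ be deterministic and arbitrary on the other boundary edges. Let $\xi^0$ be obtained from $\xi$ by setting it to zero on $\Gamma^\delta$. Then, for every $\rho>0$,
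$$
\max_A\left|\frac{\mu_\xi(A)}{\mu_{\xi^0}(A)}-1\right|\longrightarrow0\quad\text{in probability as }\delta\to0,
$$
where $A$ ranges over non-empty events determined by the spins at distance at least $\rho$ from~$\Gamma$.
\end{theorem}

For example, $\Od$ may be a rectangle with independent uniform $\pm1$ spins along its whole boundary. The theorem transfers the known scaling limits to this setting.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{thm:main}, the following statements hold in probability.
\begin{enumerate}
\item Let $\Od$ approximate a simply connected polygon with horizontal and vertical sides, whose boundary consists of a plus arc, a minus arc and $\Gamma$. The quenched law of the interface started between the plus and minus arcs, stopped at distance $\rho$ from $\Gamma$, is within $o(1)$ in total variation of its law under $\mu_{\xi^0}$. Thus its initial segments converge to those of dipolar SLE${}_3$.
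\item Let $z_1,\dots,z_n$ be distinct points at a distance from the complement of $\Od$ in $\delta\Z^2$ that is bounded below. The expectations of $\delta^{-n/8}\sigma_{z_1}\cdots\sigma_{z_n}$ under $\mu_\xi$ and $\mu_{\xi^0}$ differ by $o(1)$.
\end{enumerate}
\end{corollary}

\subsection{The effective boundary field}

Let $\langle\cdot\rangle$ denote the critical model on $\Z\times\Z_{\ge0}$ with free boundary conditions, and write $\sigma_x=\sigma_{(x,0)}$. Imposing a boundary condition $\xi_1,\dots,\xi_L$ below the sites $1,\dots,L$ amounts to weighting by
$$
w_t=\prod_{x=1}^L(1+t_x\sigma_x),\qquad t_x=\tanh(\beta\xi_x)\in[-\alpha,\alpha].
$$
Put $Z(t)=\langle w_t\rangle$. We define the \emph{effective field} through the magnetization far away:
\begin{equation}\label{eq:m}
m(t)=\lim_{u\to+\infty}\frac{\langle\sigma_uw_t\rangle}{Z(t)\,\langle\sigma_u\sigma_0\rangle}.
\end{equation}
To first order in $t$, it equals $t_1+\dots+t_L$. Throughout, $\E$ is the average over the disorder, and
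$$
\kappa:=\lim_{n\to\infty}n\langle\sigma_0\sigma_n\rangle=\frac{1+\sqrt2}{\pi}.
$$

\begin{theorem}\label{thm:flow}
There are absolute constants $c,C>0$ with the following property. Let $0<\tau\le\alpha$ and $L\ge1$, and let $t_1,\dots,t_L$ be independent and uniform on $\{\pm\tau\}$. Then
$$
\frac{\E\,m^2}{L}=\frac{\tau^2}{1+4\kappa\tau^2\log L}\cdot b(\tau,L),\qquad\text{where}\quad b(\tau,L)\ge c,\quad |b(\tau,L)-1|\le C\tau.
$$
\end{theorem}

Thus Cardy's formula holds with relative error $O(\tau)$, uniformly over all scales. It holds up to constant factors for random boundary spins, which is the case $\tau=\alpha$.

The same logarithm appears in the local estimate behind Theorem \ref{thm:main}. For $0<\eta\le1$, let $\B_\eta$ be the box of sites $(x,j)$ with $-\eta L\le x\le(1+\eta)L$ and $0\le j\le\eta L$. Its \emph{outer sites} are its neighbors on the left, on the right and above. Denote by $\langle\cdot\rangle^\zeta$ the model in $\B_\eta$ with free bottom side and with spins $\zeta=\pm1$ prescribed at the outer sites.

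\begin{proposition}\label{prop:box}
For every $\eta$ there is $C(\eta)$ such that, for $L\ge C(\eta)$ and independent symmetric $t_1,\dots,t_L\in[-\alpha,\alpha]$,
$$
\E\max_\zeta\left|\frac{\langle w_t\rangle^\zeta}{Z(t)}-1\right|\le\frac{C(\eta)}{\sqrt{\log L}}.
$$
\end{proposition}

\subsection{Remarks on the proof and related results}

Our starting point is K.~Izyurov's treatment of many boundary changes in \cite{Izy}. There, ratios of partition functions are boundary values of a Pfaffian fermionic observable $f$. Smirnov's harmonic function $\Im\int f^2$ is locally constant on the boundary, except that each marked point contributes a Poisson kernel, always with the same sign. In \cite[Lemma 3.1]{Izy} this sign is used to prove that the observable does not vanish. We use it quantitatively, with the number of marked points comparable to $L$. It yields a deterministic bound on a Dirichlet-type sum of the observable. Symmetry of the disorder forces each of the $\log L$ scales to contribute at least a constant times $\E m^2/L$ to that sum.

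Playing a deterministic bound against fluctuations on many scales is an idea of M.~Aizenman and J.~Wehr \cite{AW}. The linear equation satisfied by our observable is a lattice version of the fermionic boundary condition for a boundary field; see \cite{MW,CZ} for a constant field.

The closest rigorous results concern disorder in the bulk. Quenched convergence to SLE${}_3$ for sufficiently weak random bonds is the subject of \cite{OAI}, and interfaces in a near-critical random bulk field are studied in \cite{HPX}. Neither is used here.

We do not treat curved boundaries or fields with $|\xi_e|>1$. We expect that $b(\tau,L)\to1$ as $L\to\infty$ for every fixed $\tau$, but we do not prove it.

\section{Boundary observables and the square identity}\label{sec:obs}

\subsection{The observables}

The letters $x,y$ denote integers, and $p,q$ denote elements of $\Z+\hf$. In this section $t$ is supported on $\{1,\dots,L\}$ and $|t_x|\le\tau\le\alpha$.

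We use two classical facts. The first is the Pfaffian formula of \cite{GBK}: in a planar Ising model without field, the correlation of an even number of spins lying in order along one face is the Pfaffian of their two-point functions. This is an identity between rational functions of the edge weights, so it holds for couplings of either sign.

The second is the critical boundary two-point function \cite{MW}, see also Remark \ref{rem:K}. With $K(n):=\sgn(n)\langle\sigma_0\sigma_n\rangle$ and $T=\tan(k/2)$, it reads
\begin{equation}\label{eq:K}
K(n)=\frac1\pi\int_0^\pi a(k)\sin nk\,dk,\qquad a(k)=\frac{\sqrt{1+2T^2}-\sqrt2\,T}{\alpha}.
\end{equation}
The function $a$ is smooth on $[0,\pi]$, with $a(0)=\pi\kappa$, $a(\pi)=0$ and
$$
-a'(k)=\frac1{\sqrt2\,\alpha}\cdot\frac{1+T^2}{\sqrt{1+2T^2}\,(\sqrt{1+2T^2}+\sqrt2\,T)}\in\Big[0,\frac1{\sqrt2\,\alpha}\Big].
$$
Integration by parts gives, for all $n\in\Z$,
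\begin{equation}\label{eq:W}
nK(n)=\kappa-W(n),\qquad W(n)=O(n^{-2}),\qquad 0\le W\le\frac1{\sqrt2\,\alpha}.
\end{equation}
In the last inequality, $W$ is the convolution operator on $\ell^2(\Z)$, whose symbol is $-a'(|k|)$. We will need that
\begin{equation}\label{eq:theta}
\theta:=2\tau^2\|W\|\le\sqrt2\,\alpha<1.
\end{equation}

For $s\in\hf\Z$ put $t^s_x=\sgn(s-x)\,t_x$. Thus $t^p$ is the field $t$ reversed to the right of $p$. Given $g:\{1,\dots,L\}\to\C$, add an index $*$ larger than all integers, and define an antisymmetric matrix by $S_{xy}=K(y-x)$ and $S_{x*}=g(x)$. Write $\Pf_A$ for its Pfaffian restricted to $A$, and $t^A=\prod_{x\in A}t_x$. Then $Z(t)=\sum_{|A|\text{ even}}t^A\Pf_A$, and we set
$$
M_g(t):=\sum_{|A|\text{ odd}}t^A\Pf_{A\cup\{*\}}=\sum_yg(y)\,t_yZ(t^y),\qquad m_g:=M_g/Z.
$$
The second expression for $M_g$ is the expansion along the last column. The function $Z$ is even and positive, and $m_g$ is odd. For $u>L$ and $g=K(u-\cdot)$ we have $M_g=\langle\sigma_uw_t\rangle$. Hence the limit (\ref{eq:m}) exists and equals $m_g$ with $g\equiv1$.

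The \emph{observables} are
$$
G(s)=G(s;t):=\frac{Z(t^s)}{Z(t)},\qquad \chi^g(s):=\frac{M_g(t^s)}{Z(t)}=G(s)\,m_g(t^s),\qquad s\in\hf\Z.
$$
When $\xi=\pm1$, $G(p)$ is the factor by which the partition function changes if a boundary change is inserted or removed at $p$. We call $\chi:\hf\Z\to\C$ a \emph{solution with source $g$} if, for all integers $x$,
\begin{equation}\label{eq:sol}
\chi(x\pm\hf)=\chi(x)\pm t_x\psi(x),\quad\text{where}\quad \psi=g+K*\phi,\quad\phi(x)=t_x\chi(x).
\end{equation}
A solution is constant for $s\le\hf$ and for $s\ge L+\hf$.

\begin{lemma}\label{lem:sol}
$G$ is a solution with source $0$, and $\chi^g$ is a solution with source $g$.
\end{lemma}
\begin{proof}
Let $B$ be a set of indices of odd size. Append $x$ to it as the last index, and expand the resulting Pfaffian along the last column:
$$
\sum_{y\in B}(-1)^{|\{b\in B:\,b>y\}|}S_{yx}\Pf_{B\setminus\{y\}}=\mathbf 1_{x\notin B}\,(-1)^{|\{b\in B:\,b>x\}|}\Pf_{B\cup\{x\}}.
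$$
Take $B=A$ or $B=A\cup\{*\}$, multiply by $t^A$ and sum over $A$. With $\partial_x=\partial/\partial t_x$, this gives
$$
(\partial_xZ)(t^x)=\sum_yK(x-y)t_yZ(t^y),\qquad
(\partial_xM_g)(t^x)=g(x)Z(t)+\sum_yK(x-y)t_yM_g(t^y).
$$
Since $Z$ and $M_g$ are affine in $t_x$, these are the equations (\ref{eq:sol}).
\end{proof}

\subsection{Integrating the square}

Put $r_z(x)=1/(z-x)$ and $(f,f')=\sum_xf(x)f'(x)$, with no complex conjugation. To a solution $\chi$ we attach the Cauchy transform $\Phi(z)=(r_z,\phi)$. For two solutions, (\ref{eq:sol}) gives
\begin{equation}\label{eq:local}
(\chi\chi')(x+\hf)-(\chi\chi')(x-\hf)=2(\phi\psi'+\phi'\psi)(x).
\end{equation}
Multiply by $r_z(x)$ and sum over $x$. The kernel $K$ is odd, and $r_z(x)-r_z(y)=(x-y)r_z(x)r_z(y)$. So (\ref{eq:W}) yields, for $z\notin\{1,\dots,L\}$, the \emph{square identity}
\begin{multline}\label{eq:square}
\sum_{x=1}^Lr_z(x)\big[(\chi\chi')(x+\hf)-(\chi\chi')(x-\hf)\big]+2(r_z\phi,Wr_z\phi')\\
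=2\kappa\,\Phi(z)\Phi'(z)+2(r_z,\phi g'+\phi'g).
\end{multline}
Here primes refer to the second solution.

\begin{lemma}\label{lem:apriori}
{\rm(i)} $\sum_p(G(p)^2-1)\le C\tau^2L$.

{\rm(ii)} Let $\chi$ be a solution with source $g$ and $\chi(q)=0$. Put
$$
D=\sum_{p\ne q}\frac{|\chi(p)|^2}{(p-q)^2-\frac14}.
$$
Then $\|r_q\phi\|_2^2\le\tau^2D$, and for some $\vartheta\in[0,\theta]$,
\begin{equation}\label{eq:D}
(1-\vartheta)D=-4\Re(r_q,\phi\bar g)-2\kappa|\Phi(q)|^2.
\end{equation}
In particular, there is at most one solution with a given source that vanishes at $q$.
\end{lemma}
\begin{proof}
(i) Take $\chi=\chi'=G$ in (\ref{eq:square}) and compare the coefficients of $z^{-2}$ at infinity. Since $G(\hf)=G(L+\hf)=1$, summation by parts gives
$$
\sum_p(G(p)^2-1)+2\kappa m^2=2(\phi,W\phi)\le\theta\sum_{x=1}^LG(x)^2\le\theta\Big(L+\sum_p(G(p)^2-1)\Big).
$$
The last step uses that $G(x)$ is the mean of $G(x\pm\hf)$. Now apply (\ref{eq:theta}).

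(ii) Write $\chi_n=\chi(q+n)$. For $x=q+n+\hf$ with $n\ge0$, the Cauchy--Schwarz inequality gives
$$
|r_q(x)\chi(x)|^2=\frac{|\chi_n+\chi_{n+1}|^2}{(2n+1)^2}\le\frac1{2n+1}\Big(\frac{|\chi_n|^2}n+\frac{|\chi_{n+1}|^2}{n+1}\Big),
$$
the first term being absent for $n=0$. Summing, and doing the same for $x<q$, we get $\sum_x|r_q\chi|^2\le D$. Hence $\|r_q\phi\|_2^2\le\tau^2D$ and $0\le2(r_q\phi,Wr_q\bar\phi)\le\theta D$. In (\ref{eq:square}) with $z=q$ and $\chi'=\bar\chi$, the first sum equals $-D$ by summation by parts. This proves (\ref{eq:D}). If $g=0$, then (\ref{eq:D}) forces $D=0$, which gives uniqueness.
\end{proof}

The solution with source $g$ that vanishes at $q$ is
$$
\Psi_q(s)=\Psi_q(s;t):=\chi^g(s)-m_g(t^q)G(s)=G(s)\big(m_g(t^s)-m_g(t^q)\big).
$$
We denote the corresponding sum $D$ by $D_q$.

\subsection{Averaging over the signs}

Let $t^{pq}=(t^p)^q$ be the field $t$ reversed between $p$ and $q$, and put
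$$
Y(p,q)=\sgn(p-q)\,\big(m_g(t^p)-m_g(t^q)\big)\,\overline{\big(m_g(t)-m_g(t^{pq})\big)}.
$$
This quantity is symmetric in $p$ and $q$.

\begin{lemma}\label{lem:Y}
One has $|\Psi_q(p;t^q)|=|\Psi_q(p;t)|$ and
\begin{equation}\label{eq:Y}
Y(p,q)=\frac{|\Psi_q(p)|^2}{G(p;t)\,G(p;t^q)}\ge0.
\end{equation}
If the $t_x$ are independent and symmetric, then for every integer $r\ne0$,
\begin{equation}\label{eq:EY}
\E Y(p,q)\le\E|\Psi_q(p)|^2,\qquad\sum_q\E Y(q+r,q)=4|r|\,\E|m_g|^2.
\end{equation}
\end{lemma}
\begin{proof}
The function $\sgn(q-s)\Psi_q(s;t)$ solves (\ref{eq:sol}) for the field $t^q$, with unchanged $\phi$ and $\psi$. By uniqueness it equals $\Psi_q(s;t^q)$. As $\Psi_q(p;t^q)=G(p;t^q)(m_g(t^{pq})-m_g(t))$, we obtain (\ref{eq:Y}).

The maps $t\mapsto t^p$ preserve the law of $t$. Since $G(p;t^p)=1/G(p;t)$, the definitions give $Y(p,q)=|\Psi_q(p;t)|\,|\Psi_q(p;t^p)|$. The inequality in (\ref{eq:EY}) now follows by Cauchy--Schwarz. The substitution $t\mapsto t^{pq}$ exchanges $t^p$ and $t^q$, so for $p>q$,
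$$
\E Y(p,q)=2\,\E\big[(m_g(t^p)-m_g(t^q))\,\overline{m_g(t)}\big].
$$
For $r>0$, the sum over $q$ in each residue class modulo $r$ telescopes to $4\E|m_g|^2$, because $m_g(t^p)=\pm m_g(t)$ for $p$ near $\pm\infty$. The case $r<0$ follows by symmetry of $Y$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\subsection{A heuristic account}

This subsection is not used in the proofs. Take $g\equiv1$ and $f=1+\kappa\Phi$. On the real line, $\psi$ and $-\pi\kappa\phi$ play the roles of $\Re f$ and $\Im f$. Equation (\ref{eq:local}) then says that $\Im\int f^2$ equals $\Im z$ minus the Poisson integral of $\frac{\pi\kappa}2\chi^2$. At a zero $q$ of $\chi$ its normal derivative is $f(q)^2\ge0$, so
$$
\frac\kappa2\int\frac{\chi(p)^2}{(p-q)^2}\,dp\le1.
$$
If the effective variance were $v$, then $\Psi_q$ would resemble a Brownian motion with variance $4v|p-q|$, and the left-hand side would be about $4\kappa v\log L$. Hence $v=O(1/\log L)$. Once $\chi$ is small, $f^2$ is almost real on the boundary, and $f$ is close to the observable for the free boundary. The Pfaffian structure carries this over to partition functions.

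\subsection{Proof of Theorem \ref{thm:main} assuming three lemmas}

Let $S^\zeta_{xy}=\sgn(y-x)\langle\sigma_x\sigma_y\rangle^\zeta$, and let $\nabla$ be the forward difference in $x$.

\begin{lemma}\label{lem:smooth}
For $n\ge0$, large $L$, all $\zeta$ and all $x,y\in[-\eta L/4,(1+\eta/4)L]$,
$$
|\nabla^n\langle\sigma_x\rangle^\zeta|\le C(n,\eta)L^{-\frac12-n},\qquad|\nabla^n(S^\zeta_{xy}-S_{xy})|\le C(n,\eta)L^{-1-n}.
$$
\end{lemma}

Put $\T(g',g)=\sum_xg'(x)t_x\chi^g(x)$, and $e_k(x)=L^{-1/2}\exp(\pi ikx/2L)$ for $-2L<k\le2L$.

\begin{lemma}\label{lem:modes}
Let $L\ge4$, and let the $t_x\in[-\alpha,\alpha]$ be independent and symmetric. The random variable $|\T(e_k,e_l)|+|m_{e_k}|$ is at most $C(1+|k|+|l|)^C$, and its mean is at most $C(1+|k|+|l|)^C/\sqrt{\log L}$.
\end{lemma}

\begin{lemma}\label{lem:point}
Suppose two boundary conditions on $\Od$ differ only within distance $\varrho$ of a point $z$. Then the probabilities they give to any non-empty event determined by the spins at distance at least $\rho$ from $z$ have ratio $1+o(1)$ as $\varrho/\rho\to0$. This holds uniformly in the event, the boundary conditions, $\Od$ and $\delta\le\varrho$.
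\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:box}]
Merge the outer sites into one vertex $*$, attached by edges with couplings $\beta\zeta_u$. The graph is planar, and $*$ lies on the same face as the bottom row. We consider antisymmetric matrices indexed by $\{1,\dots,L,*\}$. Set $S^\zeta_{x*}=\langle\sigma_x\rangle^\zeta$, and in this proof set $S_{x*}=0$. Let $J_{xy}=\sgn(y-x)t_xt_y$ with $t_*=1$, so that $\Pf J_A=t^A$ for even $A$. The Pfaffian formula and the classical identity $(\sum_A\Pf J_A\Pf S_A)^2=\det(1-JS)$ give
\begin{equation}\label{eq:det}
\Big(\frac{\langle w_t\rangle^\zeta}{Z(t)}\Big)^2=\frac{\det(1-JS^\zeta)}{\det(1-JS)}=\det\big(1-\Theta(S^\zeta-S)\big),\qquad\Theta=(1-JS)^{-1}J.
\end{equation}

The matrix $\Theta$ is antisymmetric. Since $\chi^g=\pm m_g$ near $\pm\infty$, summing (\ref{eq:sol}) gives $\chi^g(x)=\sum_y\sgn(x-y)t_y\psi(y)$ and $m_g=\sum_yt_y\psi(y)$. These equations say that $\Theta$ maps the vector $(g,0)$ to $-(t\chi^g,m_g)$. Let $E$ be the matrix whose columns are the vectors $(e_k,0)$ and the unit vector at $*$. Up to sign, the non-zero entries of $E^{\top}\Theta E$ are $\T(e_k,e_l)$ and $m_{e_k}$.

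Multiply the functions in Lemma \ref{lem:smooth} by smooth cutoffs equal to $1$ on $[1,L]$, and expand them in Fourier series of period $4L$. Summation by parts in either variable shows that
$$
S^\zeta-S=E\,c\,E^{\top},\qquad|c_{kl}|\le C(n,\eta)(1+|k|+|l|)^{-n}\quad\text{for each fixed }n,
$$
uniformly in $\zeta$. Here $k$ and $l$ may equal $*$, and $|*|:=0$.

Let $N$ be diagonal with entries $(1+|k|)^{n_0}$, and let $\Xi$ be the sum of the absolute values of the entries of $N^{-1}E^{\top}\Theta EN^{-1}$. For a large absolute constant $n_0$, Lemma \ref{lem:modes} gives $\Xi\le C$ and $\E\,\Xi\le C/\sqrt{\log L}$. The determinant (\ref{eq:det}) equals $\det(1-N^{-1}E^{\top}\Theta EN^{-1}\cdot NcN)$, and the product in it has trace norm at most $C(\eta)\Xi$. So the determinant differs from $1$ by at most $e^{C(\eta)\Xi}-1\le C'(\eta)\Xi$, for all $\zeta$ at once. The ratio $\langle w_t\rangle^\zeta/Z(t)$ is positive, so it obeys the same bound.
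\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\varrho\ll\rho$, and set $\xi$ to zero on the edges of $\Gamma^\delta$ within distance $\varrho$ of the endpoints of the segments. By Lemma \ref{lem:point}, this changes the probabilities in question by a factor that tends to $1$ as $\varrho\to0$.

What remains of each segment is a row of $L\asymp\delta^{-1}$ sites. For some fixed $\eta>0$, the corresponding box $\B_\eta$ and its outer sites lie in $\Od$ and within distance $\rho/2$ of $\Gamma$, and the rest of its bottom side is free. Switching on the field along this row multiplies the law of the spins outside the box by $\langle w_t\rangle^\zeta/Z(t)$, up to normalization. This holds whatever the boundary condition is elsewhere. By Proposition \ref{prop:box}, the factor tends to $1$ uniformly in $\zeta$, in probability. We remove the field from the segments one at a time, let $\delta\to0$, and then let $\varrho\to0$.
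\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The stopped interface is determined by the spins at distance at least $\rho/2$ from $\Gamma$. Under $\mu_{\xi^0}$ the interface converges to dipolar SLE${}_3$ \cite{HK,IzyFree}. For the second part, condition on the spins outside small disjoint discs around the $z_i$. The conditional expectation of $\sigma_{z_1}\cdots\sigma_{z_n}$ is the same under both measures. It is $O(\delta^{n/8})$, because the magnetization in a disc with plus boundary conditions is $O(\delta^{1/8})$ \cite{CHI15}. Theorem \ref{thm:main} applies to this function of the spins adjacent to the discs.
\end{proof}

\subsection{Proofs of the three lemmas}

\begin{proof}[Proof of Lemma \ref{lem:modes}]
For $4\le d\le L$, let $\mathcal C_d$ be the curve of points at distance $d$ from $[1,L]$. In this proof, $A\lesssim B$ means $A\le C(L/d)^CB$. For $w\in\mathcal C_d$ we take the source $g=r_w$ and abbreviate
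$$
m_w=m_{r_w},\quad\chi^w=\chi^{r_w},\quad\T(z,w)=\T(r_z,r_w),\quad\N(w)=\sum_{-L<p<2L+1}|\chi^w(p)|^2.
$$

\emph{Step 1: deterministic bounds.} Let $\chi=\chi'$ be $G$ or $\chi^w$. Then $\chi^2$ has the same value at both ends. Summation by parts bounds the left-hand side of (\ref{eq:square}) by $Cd^{-2}\sum_{-L<p<2L+1}|\chi(p)|^2$ whenever $z$ is at distance at least $d/2$ from $[1,L]$. For $\chi=G$ we have $\Phi(w)=m_w$, so Lemma \ref{lem:apriori}(i) gives $|m_w|\lesssim L^{-1/2}$. This holds for every field, in particular for $t^p$. Using Lemma \ref{lem:apriori}(i) again,
\begin{equation}\label{eq:det1}
|m_w|\lesssim L^{-1/2},\qquad\N(w)\lesssim1.
\end{equation}

Now take $\chi=\chi^w$. Summing (\ref{eq:local}) over $x$ gives $\T(w,w)=0$. Since $r_zr_w=(r_z-r_w)/(w-z)$, the right-hand side of (\ref{eq:square}) is $2\kappa\T(z,w)^2+4\T(z,w)/(w-z)$. Therefore $v(z):=\kappa(w-z)\T(z,w)$ satisfies
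$$
|v(v+2)|\le\epsilon:=CL^2d^{-2}\N(w)
$$
in the closed region between $\mathcal C_{d/2}$ and $\mathcal C_d$. This region is connected, and $v(w)=0$. If $\epsilon<1$, then $\Re v$ never equals $-1$, so $|v+2|\ge1$ and $|v|\le\epsilon$. If $\epsilon\ge1$, then $|v|\le2+\sqrt\epsilon\le3\epsilon$. In either case $|\T(z,w)|\le C\epsilon/d$ on $\mathcal C_{d/2}$. By the maximum principle outside that curve,
\begin{equation}\label{eq:det2}
|\T(z,w)|\lesssim\N(w)/L,\qquad z,w\in\mathcal C_d.
\end{equation}

\emph{Step 2: the variance of $m_w$.} Let $q$ be within distance $d/2$ of $[1,L]$, and apply (\ref{eq:D}) to $\Psi_q$. We have $(r_q,\phi\bar g)=(\Phi(q)-\Phi(\bar w))/(\bar w-q)$. Moreover, by (\ref{eq:det1}) and (\ref{eq:det2}),
$$
|\Phi(\bar w)|=|\T(\bar w,w)-m_w(t^q)m_{\bar w}(t)|\lesssim1/L.
$$
Maximizing over $|\Phi(q)|$, we get
\begin{equation}\label{eq:Dw}
(1-\theta)D_q\le\frac2{\kappa|w-q|^2}+\frac{4|\Phi(\bar w)|}{|w-q|}\lesssim L^{-2}.
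\end{equation}
For $1\le r\le d/2$, only such $q$ contribute to the sum in (\ref{eq:EY}). Divide that sum by $r^2$ and add over $r$:
$$
4\,\E|m_w|^2\sum_{1\le r\le d/2}\frac1r\le\sum_q\E D_q\lesssim\frac1L.
$$
Since $\log L\lesssim\log d$, we obtain $\E|m_w|^2\lesssim1/(L\log L)$.

\emph{Step 3: the mean of $\N(w)$.} Split $\{\hf,\dots,L+\hf\}$ into $n=\lceil\sqrt{\log L}\,\rceil$ intervals of length at most $CL/n$, and pick a point $q$ in each. On that interval write $\chi^w=\Psi_q+m_w(t^q)G$. By (\ref{eq:Dw}) and Lemma \ref{lem:apriori}(i), its contribution to $\N(w)$ is $\lesssim n^{-2}+L|m_w(t^q)|^2$. The remaining $p$ contribute at most $2L|m_w|^2$. Hence
$$
\E\,\N(w)\lesssim\frac1n+\frac n{\log L}\lesssim\frac1{\sqrt{\log L}}.
$$

Finally, take $d=\max\{4,L/(1+|k|+|l|)\}$. On $\mathcal C_d$, which has length $O(L)$, the entire functions $e_k$ and $e_l$ are $O(L^{-1/2})$. Insert $e_k=\frac1{2\pi i}\oint_{\mathcal C_d}e_k(z)r_z\,dz$, and likewise for $e_l$, into $m_{e_k}$ and $\T(e_k,e_l)$. Step 1 gives the deterministic bound, and Steps 2 and 3 with (\ref{eq:det2}) give the bound on the mean.
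\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:smooth}]
Constants may depend on $n$ and $\eta$. We treat together the cases $\mathcal O=1$, $\epsilon=1$ and $\mathcal O=\sigma_y$, $\epsilon=1/L$.

\emph{Step 1: the observable in the box.} For a dual vertex $v$ with abscissa $p$, let $\mu_v$ be the product of $e^{-2\beta\sigma_u\sigma_{u'}}=\sqrt2-\sigma_u\sigma_{u'}$ over the horizontal edges $uu'$ directly below $v$. For a site $u$ adjacent to $v$, put $X(u,v)=\langle\sigma_u\mu_v\mathcal O\rangle^\zeta$, multiplied by $\sgn(p-y)$ if $\mathcal O=\sigma_y$. Denote its values at the south-west, south-east, north-west and north-east corners of $u=(x,j)$ by $A_j(x)$, $B_j(x)$, $A'_j(x)$, $B'_j(x)$. Then
\begin{equation}\label{eq:prop}
\begin{aligned}
A'_j(x)&=\sqrt2A_j(x)-B_j(x-1),&\quad B'_j(x)&=\sqrt2B_j(x)-A_j(x+1),\\
A_{j+1}(x)&=\sqrt2A'_j(x)+B'_j(x),&\quad B_{j+1}(x)&=\sqrt2B'_j(x)+A'_j(x).
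\end{aligned}
\end{equation}
The first line follows by expanding the top factor of $\mu_v$. The second follows by reversing the spins at $(x,0),\dots,(x,j)$. On the bottom row $A_0=B_0$, except that $B_0(y)=-A_0(y)=1$ when $\mathcal O=\sigma_y$.

The relations (\ref{eq:prop}) are the propagation equations of an s-holomorphic function. We use the following facts from \cite[Proposition 3.6, Lemma 3.8, Proposition 3.11, Theorem 3.12]{CS}. There is a function $H$ with $H(v)-H(u)=X(u,v)^2$, and it is superharmonic on sites. If $H+\mathrm{const}\ge0$ in a disc of radius $r\ge r_0$, then its values in the concentric disc of radius $r/2$ are comparable. Also, $X^2$ at the center of such a disc is at most $C/r$ times the oscillation of $H$ in the disc.

\emph{Step 2: a bound on $X$.} Because $\zeta^2=1$, the function $H$ is constant on the outer sites; normalize it to be $0$ there. Below the bottom row it equals the constant $c_0=(\langle\mathcal O\rangle^\zeta)^2$, and on the bottom row $H\le c_0$. Continue $X$ to row $-1$ by the second line of (\ref{eq:prop}). This gives
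$$
H(x,-1)-H(x,0)=(2\sqrt2A_0B_0-A_0^2-B_0^2)(x),
$$
which equals $2\alpha(c_0-H(x,0))$ when $A_0(x)=B_0(x)$.

Let $\Delta$ be the Laplacian on $\B_\eta$ in which each bottom site is joined, with conductance $2\alpha$, to an additional boundary vertex. Put $h=c_0-H$, with $h=0$ at that vertex. Then $\Delta h\ge0$, except that $\Delta h(y,0)\ge-4\sqrt2$ when $\mathcal O=\sigma_y$. Let $U$ have the same boundary values as $h$ and satisfy these relations with equality. Then $V=U-h$ is non-negative and superharmonic, and $V\le U$ on the bottom row.

Call a site \emph{regular} if it is at distance at least $c_1L$ from the outer sites and, when $\mathcal O=\sigma_y$, from $(y,0)$. Here $c_1>0$ is any small constant. At regular sites, the gambler's ruin estimate gives
$$
0\le U(x,j)\le C(j+1)\big(c_0L^{-1}+L^{-2}\big).
$$
For $\mathcal O=1$ this shows that $(\langle\sigma_x\rangle^\zeta)^2=h(x,0)\le C/L$. Hence $c_0\le C\epsilon$ and $U(x,j)\le C\epsilon(j+1)/L$ in both cases.

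Let $(x,j)$ be regular with $j$ larger than a constant, and take a disc around it whose radius is a small multiple of $j$. In this disc $H-c_0\ge-C\epsilon j/L$, since $h\le U$. There is a regular bottom site within distance $Cj$, if we decrease $c_1$. The random walk from that site reaches the concentric disc of half the radius with probability at least $c/j$. As $V$ is superharmonic, $H-c_0\le V\le C\epsilon j/L$ at some site of the smaller disc. The facts quoted in Step 1 now give
\begin{equation}\label{eq:X}
|X|\le C\sqrt{\epsilon/L}\quad\text{at regular sites}.
\end{equation}
For bounded $j$, this follows by solving (\ref{eq:prop}) downwards.

\emph{Step 3: derivatives.} If $\mathcal O=\sigma_y$, replace $X$ by the difference of the observables for two outer conditions $\zeta$ and $\zeta'$. This suffices, because $S_{xy}$ is an average of the $S^{\zeta'}_{xy}$. Put $P=A+B$ and $F=A-B$, so that $F_0\equiv0$. We must show that $\nabla^nP_0=O(\epsilon_n)$, where $\epsilon_n=\sqrt{\epsilon/L}\,L^{-n}$.

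Let $\mathsf e$ be the shift in $x$, and put $\mathsf c=(\mathsf e+\mathsf e^{-1})/2$, $\mathsf s=(\mathsf e-\mathsf e^{-1})/2$. Then (\ref{eq:prop}) becomes
\begin{equation}\label{eq:PF}
P_{j+1}-P_j=\alpha^{-1}\big((1-\mathsf c)P_j-\mathsf sF_j\big),\qquad F_{j+1}-F_j=\alpha\big(\mathsf sP_j-(1-\mathsf c)F_j\big).
\end{equation}
The transfer matrix has determinant $1$ and trace $4-2\mathsf c$, so $F$ is discrete harmonic. By (\ref{eq:X}) and the maximum principle, $F=O(\epsilon_0)$ in $\B_{\eta/2}$. By odd reflection and interior estimates, all its differences of order $n$ are $O(\epsilon_n)$ in $\B_{\eta/3}$.

Let $n\ge1$ and $R_j=\nabla^nP_j$. Since $2\mathsf s=(1+\mathsf e^{-1})\nabla$, the second equation in (\ref{eq:PF}) gives $(1+\mathsf e^{-1})R_j=O(\epsilon_n)$. Since $1-\mathsf c=2-\hf(1+\mathsf e)(1+\mathsf e^{-1})$, the first then gives
$$
R_{j+1}(x)=(3+2\sqrt2)R_j(x)+O(\epsilon_n).
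$$
Solve this downwards from the height $\lfloor\eta L/4\rfloor$, where (\ref{eq:X}) applies. We get $R_0=O(\epsilon_n)$. The case $n=0$ follows from the case $n=1$ and (\ref{eq:X}).
\end{proof}

\begin{rem}\label{rem:K}
The recursion (\ref{eq:PF}) also gives (\ref{eq:K}). In the half-plane with $\mathcal O=\sigma_0$, one has $P_0=2K$ and $F_0=-2\cdot\mathbf 1_{\{0\}}$, and $|X|\le\langle\mu_v\rangle\le1$. So for $k\ne0$ the Fourier transform of $(P_0,F_0)$ lies along the contracting eigenvector of the transfer matrix. This gives $\widehat K(k)=-ia(k)$ for $0<k<\pi$.
\end{rem}

\begin{proof}[Proof of Lemma \ref{lem:point}]
Let $\pi(s,s')$ be the joint law of the spins $s$ within distance $2\varrho$ of $z$ and the spins $s'$ at distance at least $\rho$. Marginals of log-supermodular measures are log-supermodular \cite{KR}. Therefore
$$
1\le\frac{\pi(s,s')\,\pi(-,-)}{\pi(s,-)\,\pi(-,s')}\le\frac{\pi(+,+)\,\pi(-,-)}{\pi(+,-)\,\pi(-,+)}=:e^{4\gamma}.
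$$
So the conditional laws of $s'$ given different $s$ agree up to a factor $e^{8\gamma}$. These conditional laws are the same for both boundary conditions, and it remains to show that $\gamma\to0$.

Merge each of the two groups of spins into one vertex. Add fields at these two vertices so that their joint law is proportional to $e^{\gamma ss'}$; their covariance is then $\tanh\gamma$. By the inequality of Ding, Song and Sun \cite{DSS}, the covariance of two spins of a ferromagnet in an arbitrary external field is at most their correlation in zero field. In the random-cluster representation, the latter is at most the probability of an open crossing of the annulus with radii $2\varrho$ and $\rho$ under wired boundary conditions. This probability tends to zero with $\varrho/\rho$, uniformly in $\delta\le\varrho$ \cite{DHN}.
\end{proof}

\section{Proof of Theorem \ref{thm:flow}}

In this section $g\equiv1$ and $|t_x|=\tau$ for $1\le x\le L$. Put $I=\{\hf,\dots,L-\hf\}$.

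\subsection{A sum rule and the upper bound}

For the solution $\Psi_q$, identity (\ref{eq:D}) reads
\begin{equation}\label{eq:rule}
(1+\kappa\Phi(q))^2+(1-\vartheta)\frac\kappa2D_q=1,\qquad0\le\vartheta\le\theta=O(\tau^2).
\end{equation}
In particular, $\frac\kappa2D_q\le1+C\tau^2$ for all $q$. By (\ref{eq:W}), $K(q\pm\hf-y)-\kappa r_q(y)=O(|q-y|^{-2})$. Hence
\begin{equation}\label{eq:psi}
|\psi(q\pm\hf)-1-\kappa\Phi(q)|\le C\|r_q\phi\|_2\le C\tau\sqrt{D_q}.
\end{equation}
Also, $\Psi_q(q\pm1)=\pm2t_{q\pm1/2}\,\psi(q\pm\hf)$ by (\ref{eq:sol}). Set
$$
\omega(r)=\frac{\kappa}{2(r^2-\frac14)}+\frac{\mathbf 1_{r=1}}{4\tau^2},\qquad Q_q=\sum_{p\ne q}\omega(p-q)\Psi_q(p)^2.
$$
For $q\in I$ we have $Q_q=\psi(q+\hf)^2+\frac\kappa2D_q$. So (\ref{eq:rule}) and (\ref{eq:psi}) give, for \emph{every} choice of the signs,
\begin{equation}\label{eq:Q}
|Q_q-1|\le C\tau\ \text{ and }\ Q_q\ge c\quad(q\in I),\qquad\sum_{q\ne p}\omega(p-q)\Psi_p(q)^2\le C\quad(\text{all }p).
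\end{equation}
For $q\notin I$ we have $Q_q=\frac\kappa2D_q\le1+C\tau^2$.

Let $R=\lfloor\tau L\rfloor$. In $\omega$, keep the second term, and keep the first term for $|r|\le R$. At most $L+2R$ values of $q$ contribute to the corresponding sums in (\ref{eq:EY}). Therefore
$$
\E m^2\,\big(\tau^{-2}+4\kappa\log(R+1)\big)\le(1+C\tau)(L+2R).
$$
Since $\log L\le\log(R+1)+\log(1/\tau)$, this proves $b(\tau,L)\le1+C\tau$.

For the lower bounds, put
$$
\Sigma=\sum_{q\in I}\sum_{p\ne q}\omega(p-q)\,\E Y(p,q).
$$
For $|p-q|\le L$ use (\ref{eq:EY}) and $Y\ge0$. For $|p-q|>L$ use $\E Y\le4\E m^2$, which follows from the definition of $Y$. We obtain
\begin{equation}\label{eq:Sigma}
\Sigma\le\E m^2\,\big(\tau^{-2}+4\kappa\log L+C\big).
\end{equation}
It remains to show that $\Sigma\ge(1-C\tau)L$ and $\Sigma\ge cL$.

\subsection{The lower bound for weak disorder}

Let $\epsilon_p(t)=(1-1/G(p;t))_+$. By (\ref{eq:Y}), $Y(p,q)\ge\Psi_q(p)^2(1-\epsilon_p(t)-\epsilon_p(t^q))$. Since $\Psi_q(p)^2$ is invariant under $t\mapsto t^q$,
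$$
\Sigma\ge\sum_{q\in I}\E Q_q-2\,\E\sum_{q\in I}\sum_{p\ne q}\omega(p-q)\Psi_q(p)^2\epsilon_p(t).
$$
The definition of $\Psi$ gives $G(q)^2\Psi_q(p)^2=G(p)^2\Psi_p(q)^2$. Together with $1\le|G(q)^2-1|+G(q)^2$, this yields
$$
\Psi_q(p)^2\epsilon_p\le\Psi_q(p)^2\,|G(q)^2-1|+\Psi_p(q)^2\,|G(p)^2-1|.
$$
By (\ref{eq:Q}), it follows that $\Sigma\ge(1-C\tau)L-C\,\E\sum_p|G(p)^2-1|$. The variables $G(p)$ and $1/G(p)$ have the same law, so $\E(G-1/G)^2=2\E(G^2-1)$. By Cauchy--Schwarz and Lemma \ref{lem:apriori}(i),
$$
\E\sum_p|G(p)^2-1|\le\Big(\E\sum_{p\in I}G(p)^2\Big)^{\frac12}\Big(2\,\E\sum_p(G(p)^2-1)\Big)^{\frac12}\le C\tau L.
$$
Thus $\Sigma\ge(1-C\tau)L$. This also gives $\Sigma\ge L/2$ for $\tau$ below an absolute constant $\tau_0$.

\subsection{The lower bound for strong disorder}

Let $\tau\ge\tau_0$, so that $\omega(r)\asymp r^{-2}$. The denominator in (\ref{eq:Y}) may now be large, so we will replace $p$ by nearby points where $G$ is controlled. Fix a small $\epsilon>0$. Constants written without an argument do not depend on it.

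We have $\sum_{p\in I}\E G(p)^{-2}=\sum_{p\in I}\E G(p)^2\le CL$, and $\sum_{j\ge1}4^j\mathbf 1_{G^{-2}>4^j}\le2G^{-2}$. So there is $\Lambda=4^j$ with $1\le j\le C\epsilon^{-2}$ such that
$$
\E\,\#\{p:G(p)^2<1/\Lambda\}\le\epsilon^2L/\Lambda.
$$
Put $\nu=\epsilon/\Lambda$. Call $q\in I$ \emph{good} if, for all integers $r\ge1$,
$$
\#\{p:|p-q|\le2r,\ G(p)^2<1/\Lambda\}\le\frac{\nu r}4,\qquad\sum_{|p-q|\le2r}\big(G(p;t)^2+G(p;t^q)^2\big)\le\frac r\epsilon.
$$
By the weak-type maximal inequality, and since $t^q$ has the law of $t$, the expected number of $q\in I$ that are not good is at most $C\epsilon L$. We take $\epsilon$ so small that this is at most $L/2$.

Let $q$ be good and $r=|p-q|\ge1$. There are at least $\nu r$ points $p'$ with $|p'-p|\le\nu r$. At least $\nu r/2$ of them satisfy both $G(p';t)^2\ge1/\Lambda$ and $G(p';t^q)^2\le4/(\epsilon\nu)$. For those points, the definition of $\Psi$ and (\ref{eq:Y}) give
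$$
(m(t^p)-m(t^{p'}))^2\le\Lambda\,\Psi_p(p')^2,\qquad(m(t^{p'})-m(t^q))^2\le C(\epsilon)\,Y(p',q).
$$
Averaging over them,
\begin{equation}\label{eq:avg}
\frac{\Psi_q(p)^2}{r^2}\le\frac{4G(p)^2}{\nu r^3}\sum_{|p'-p|\le\nu r}\big(\Lambda\,\Psi_p(p')^2+C(\epsilon)\,Y(p',q)\big).
\end{equation}

Sum (\ref{eq:avg}) over good $q$ and all $p\ne q$, and take expectations. By (\ref{eq:Q}), the left-hand side gives at least $cL$.

In the first term on the right, only $p$ within distance $L$ of $[1,L]$ contribute. Indeed, for other $p$, the points $p$ and $p'$ lie on the same side of $[1,L]$, and $\Psi_p(p')=0$. Summing first over $q$ with $r\ge|p-p'|/\nu$, we bound this term by
$$
C\nu\Lambda\sum_{-L<p<2L+1}G(p)^2D_p\le C\epsilon L.
$$

In the second term, $r$ is within a factor $2$ of $|p'-q|$. Summing first over $p$ and using that $q$ is good, we bound its expectation by $C(\epsilon)\Sigma$.

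Hence $cL\le C\epsilon L+C(\epsilon)\Sigma$. Choosing $\epsilon$ small gives $\Sigma\ge c'L$. In view of (\ref{eq:Sigma}), this completes the proof of Theorem \ref{thm:flow}.\qed

\end{document}
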